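\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\ints}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
For $p$ odd, the dihedral groups $D_{p^n}$ are now known to be local Oort groups, with a ring of definition for the lift that may vary with the extension. We prove that one discrete valuation ring suffices for all local $D_{p^n}$-extensions, however large their ramification. The same holds for every group with cyclic $p$-Sylow subgroup and all extensions with vanishing KGB obstruction. For dihedral groups and $p\geq5$, the ring cannot be cyclotomic. For $D_p$ with $p\geq17$, we determine exactly which rings work.
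\end{abstract}

\title{Local Oort groups and uniform rings of definition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Throughout, $p$ is an odd prime and $k\supseteq\Fb$ is an algebraically closed field. A \emph{local $G$-extension} is a $G$-Galois extension $k[[z]]/k[[s]]$. By a \emph{finite extension} of a complete DVR we mean the valuation ring of a finite extension of its fraction field. We study the following form of the local lifting problem.

\begin{problem}[Local lifting over a given ring]\label{Plift}
Given a local $G$-extension, for which finite extensions $R$ of $W(k)$ is the action of $G$ on $k[[z]]$ the reduction of an $R$-linear action on $R[[Z]]$? Can $R$ be chosen in terms of $G$ alone?
\end{problem}

If some $R$ exists for every local $G$-extension over every $k$, then $G$ is a \emph{local Oort group}. Such a group is cyclic, or is the dihedral group $D_{p^n}$ of order $2p^n$ (\cite[Theorem 3.3]{CGH1}). The cyclic groups are local Oort by Obus--Wewers and Pop (\cite{OW}, \cite{Pop}). Among dihedral groups, $D_p$ was treated by Bouw--Wewers (\cite{BW}), $D_9$ by Obus (\cite{Ob1}), and $D_{25}$ and $D_{27}$ by Dang, Das, Karagiannis, Obus and Thatte (\cite{DDKOT}). An obstruction proposed for $D_{125}$ in \cite{KT} was shown to vanish in \cite{DV}. Very recently, Kalita and Ray settled $D_{p^2}$ (first version of \cite{KR}), and Hayashi settled $D_{p^n}$ for all $n$ (\cite{Ha}).

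Less is known about the second question. Cyclic groups of order $p^nm$ with $p\nmid m$ and $n\leq2$ need only $W(k)[\zeta_{p^n}]$ (\cite{SOS}, \cite{GM1}). For arbitrary cyclic groups, Pop obtains a ring that depends on a bound for the degree of the different (\cite[Theorem 1.1]{Pop}). To our knowledge, the results on dihedral groups do not provide a ring independent of the extension. We prove that there is one.

\begin{theorem}\label{Tdihedral}
For every odd $p$ and every $n\geq1$ there is a finite extension $R$ of $W(\Fb)$ such that every local $D_{p^n}$-extension, over every $k$, lifts over $R\otimes_{W(\Fb)}W(k)$.
\end{theorem}

This is a case of a result on all groups $G=\ints/p^n\rtimes\ints/m$ with $p\nmid m$. Write $u_1<\dots<u_n$ for the upper jumps of the $\ints/p^n$-subextension. The KGB obstruction to lifting (\cite{CGH2}) vanishes exactly when $G$ is cyclic or $u_1\equiv-1\pmod m$. If it vanishes and $G$ is not cyclic, then $m\mid p-1$ and all $u_i\equiv-1\pmod m$ (\cite[Proposition 1.6, Remark 1.7]{Ob1}). For $D_{p^n}$ it always vanishes.

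\begin{theorem}\label{Tmain}
Let $G=\ints/p^n\rtimes\ints/m$ with $p\nmid m$. There is a finite extension $R_G$ of $W(\Fb)$ such that every local $G$-extension with vanishing KGB obstruction, over every $k$, lifts over $R_G\otimes_{W(\Fb)}W(k)$.
\end{theorem}

The existence of \emph{some} lift is \cite[Conjecture 1.9]{Ob1}, and a later version of \cite{KR} announces a proof of a refinement of that conjecture. We do not use these existence results, and what we claim as new is the uniformity. The local-global principle (\cite[Theorem 3.1]{Ob2}) turns Theorem~\ref{Tmain} into a statement with no dependence on the genus.

\begin{corollary}
For every finite group $G$ there is a finite extension $R$ of $W(\Fb)$ with the following property. If a $G$-cover of smooth projective $k$-curves has cyclic wild inertia groups and lifts to characteristic zero, then it lifts over $R\otimes_{W(\Fb)}W(k)$.
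\end{corollary}

The cyclic case suggests taking $R_G=W(\Fb)[\zeta_{p^n}]$. This is false in general. Let $e(R)$ denote the absolute ramification index, and put
\[
L=\operatorname{lcm}(1,3,5,\dots,p-2),\qquad e_p=L(p-1)/2 .
\]

\begin{theorem}\label{Tsharp}
Let $R$ be a finite extension of $W(k)$.
\begin{enumerate}[\upshape(i)]
\item If a local extension with non-abelian group $\ints/p^n\rtimes\ints/m$ and $u_1<p$ lifts over $R$, then $u_1\mid e(R)$. If all local $D_{p^n}$-extensions lift over $R$, then $e_p\mid e(R)$.
\item Let $p\geq17$. Then all local $D_p$-extensions lift over $R$ if and only if $e_p\mid e(R)$. Thus $W(k)[p^{1/e_p}]$ is the smallest ring that works.
\end{enumerate}
\end{theorem}

\begin{remark}
For $p\geq5$, a $D_{p^n}$-extension with $u_1=p-2$ therefore lifts over no ring $W(k)[\zeta_N]$. This applies, for instance, to $D_{25}$.
\end{remark}

\begin{remark}
Our proof of Theorem~\ref{Tmain} does not give $R_G$ explicitly, and we do not know whether it can always be taken tamely ramified over $W(\Fb)[\zeta_{p^n}]$. We do not treat $p=2$. The restriction $p\geq17$ comes from an estimate in \S\ref{SDp}.
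\end{remark}

\subsection{Outline of the paper}
In \S\ref{Sdata} we introduce $\epsilon$-data. These are differential forms over the Witt vectors of a ring of characteristic $p$, subject to a Cartier equation. They replace the isolated differential data of \cite{Ob1} and \cite{DDKOT}. In \S\ref{Scriterion} we show that an $\epsilon$-datum over $k[[\varpi]]$ gives a lift over a ring determined by $\epsilon$ (Proposition~\ref{Pcriterion}). That section borrows Fontaine's element $[\epsilon]-1$, as well as the exponentials of Dwork, Matsuda and Pulita (\cite{Ma}, \cite{Pu}).

In \S\ref{Sexistence} we construct $\epsilon$-data in two ways. Proposition~\ref{Porigin} is equivariant, but needs a field extension. It uses flatness in place of isolatedness, an idea that also appears in \cite{KR} and \cite{Ha}. Proposition~\ref{Pcluster} is not equivariant, but needs no separable field extension.

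In \S\ref{Suniform} we split an arbitrary pole into one pole of bounded order at the origin and many poles of bounded order elsewhere, following Pop (\cite{Pop}) and Obus (\cite[\S3]{Ob1}). We choose the splitting so that its denominators stay bounded as the number of poles grows. Only the pole at the origin then calls for a separable extension, and Theorem~\ref{Tmain} follows. Theorem~\ref{Tsharp} is proved in \S\ref{Ssize}.

\section{Differential data over the Witt vectors}\label{Sdata}

Until the proof of Theorem~\ref{Tmain}, $m$ is a divisor of $p-1$, possibly $1$. Let $H\subseteq\Fp^\times$ be the subgroup of order $m$, identified with its Teichm\"uller lift.

Let $A$ be a perfect domain of characteristic $p$. A \emph{form} over $W_n(A)$ is a series
\[
\Gamma=\sum_{j\geq0}\gamma_jT^{-j}\,\frac{dT}{T},\qquad \gamma_j\in W_n(A).
\]
Polynomials in $T$ act on forms by multiplication followed by deletion of the terms $T^i\,dT$ with $i\geq0$. The forms killed by a monic polynomial $P$ are the expansions at infinity of the $b\,dT/P$ with $\deg b<\deg P$. Such a form is determined by its first $\deg P$ coefficients, which are arbitrary. With $F$ the Witt vector Frobenius, set
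\[
\Car(\Gamma)=\sum_{j\geq0}F^{-1}(\gamma_{pj})\,T^{-j}\,\frac{dT}{T}.
\]
For $n=1$ this is the Cartier operator.

For a monic $P=\prod(T-x)\in A[T]$, put $[P]=\prod(T-[x])\in W_n(A)[T]$. The operator $\Car$ preserves the forms killed by $[P]$. Indeed, $[P]\Car(\Gamma)=\Car\bigl(\prod(T^p-[x]^p)\,\Gamma\bigr)$, and $[P]$ divides $\prod(T^p-[x]^p)$.

For $\epsilon\in A$ we write
\[
\lambda=\epsilon-1,\qquad \mu=[\epsilon]-1,\qquad \xi=1+[\epsilon^{1/p}]+\dots+[\epsilon^{1/p}]^{p-1}.
\]
Then $\mu=\xi F^{-1}(\mu)$, and $\xi$ reduces to $\lambda^{1-1/p}$ modulo $p$. If $\epsilon=1$, then $\xi=p$.

\begin{definition}
Let $1\leq u_1<\dots<u_n$. An \emph{$\epsilon$-datum} of type $(u_1,\dots,u_n)$ over $A$ consists of monic polynomials $P_1\mid\dots\mid P_n$ in $A[T]$ with $\deg P_i=u_i+1$, and a form $\Gamma$ over $W_n(A)$, such that
\[
[P_i]\,\Gamma\equiv0\pmod{p^i}\quad(1\leq i\leq n),\qquad \Car(\Gamma)=\xi\Gamma .
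\]
It is \emph{equivariant} if all $P_i\in A[T^m]$ and $\gamma_j=0$ for $j\not\equiv-1\pmod m$.
\end{definition}

A datum over a domain $A$ that is not perfect means a datum over its perfection with $P_i\in A[T]$ and $\gamma_j\in W_n(A)$. A datum is determined by the $P_i$ and $\gamma_0,\dots,\gamma_{u_n}$. These are subject to finitely many equations, which become polynomial when raised to the $p$th power.

\begin{definition}
A $1$-datum over a field $\kappa$ is a \emph{polar datum at $y\in\kappa$} if, for all $i$, we have $P_i=(T-y)^{u_i+1}$ and
\[
(T-[y])^{u_i}\,\Gamma\equiv p^{i-1}[\ell_i]\,\frac{dT}{T-[y]}\pmod{p^i}\qquad\text{with }\ell_i\neq0 .
\]
The $\ell_i$ are its \emph{leading coefficients}. A \emph{deformation} of it is an $\epsilon$-datum with $\epsilon\neq1$, over a valuation ring with residue field $\kappa$, that reduces to it. In particular, $\epsilon$ reduces to $1$.
\end{definition}

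\begin{example}\label{Elocal}
Take a local $G$-extension with vanishing KGB obstruction, where $G=\ints/p^n\rtimes\ints/m$ is non-abelian or $m=1$. Write $s=t^m$. The Artin--Schreier--Witt class of $k((z))/k((t))$ has a unique representative $\sum_{p\nmid j}c_j[t^{-j}]$, with $j>0$ and $c_j\in W_n(k)$ almost all zero. The upper jumps are
\[
u_i=\max\{\,jp^r : p^rc_j\not\equiv0 \bmod p^i\,\}
\]
(see, e.g., \cite{KW}). The group $H$ acts on this class through a character. By uniqueness, all $j$ with $c_j\neq0$ are therefore congruent to $u_1\equiv-1$ modulo $m$. Hence
\[
\ol\Gamma=-\sum_{p\nmid j}\ \sum_{r=0}^{n-1}jp^rF^{r-n}(c_j)\,T^{-jp^r}\,\frac{dT}{T}
\]
is an equivariant polar datum at $0$ of type $(u_1,\dots,u_n)$. We call it \emph{the datum of the extension}.
\end{example}

\begin{lemma}\label{Lresidues}
For an $\epsilon$-datum over a field $K$ with $\epsilon\neq1$, there are unique $a_x\in\ints/p^n$, for $x\in\ol K$, such that
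\[
\mu\Gamma=\sum_xa_x\,\frac{dT}{T-[x]}.
\]
We have $a_x\equiv0\pmod{p^i}$ unless $P_i(x)=0$. The function $x\mapsto a_x$ is Galois invariant, and in the equivariant case $a_{\alpha x}=\alpha a_x$ for $\alpha\in H$. If the datum is a deformation, then $\sum_xa_x=0$.
\end{lemma}

\begin{proof}
The form $\mu\Gamma$ is fixed by $\Car$, as is each $dT/(T-[x])$. Modulo $p$, a rational form fixed by $\Car$ has simple poles with residues in $\Fp$. Subtracting a lift and dividing by $p$, we obtain the expansion by induction on $n$.

The forms $dT/(T-[x])$ are linearly independent, and $[P_i]$ acts on $dT/(T-[x])$ by a unit if $P_i(x)\neq0$. This gives the uniqueness, the congruences and the symmetries. Lastly, $\sum a_x=\mu\gamma_0$. For a deformation, this element of $\ints/p^n$ maps to zero in $W_n(\kappa)$, so it is zero.
\end{proof}

\begin{lemma}\label{Lstep}
Take an $\epsilon$-datum of type $(u_1,\dots,u_{n-1})$ over a perfect domain $A$, and let $P=P_{n-1}$. Lift its form to a form $\widetilde\Gamma$ over $W_n(A)$ killed by $[P]$, equivariantly if the datum is equivariant. Define a form $\eta$ over $A$ by $(\xi-\Car)\widetilde\Gamma=p^{n-1}\eta$.
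\begin{enumerate}[\upshape(i)]
\item We have $P\eta=0$. The polynomial $P_n=Pf$ and the form $\widetilde\Gamma+p^{n-1}\omega$ extend the datum if and only if $Pf\omega=0$ and
\begin{equation}\label{Ecartier}
\Car(\omega)=\lambda^{1-1/p}\,\omega+\eta .
\end{equation}
\item Suppose that the datum is a deformation of a polar datum at $0$, or of one at $1$ with $u_{n-1}\geq2$. Then the reduction $\ol\eta$ has a pole of order exactly $u_{n-1}+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the definitions. For (ii), let $u'=u_{n-1}$ and reduce $\widetilde\Gamma$ to $W_n(\kappa)$. The coefficient of the pole of order $u'+1$ in $p\widetilde\Gamma$ is $p^{n-1}[\ell_{n-1}]$. We must show that the corresponding coefficient of $\Car(\widetilde\Gamma)$ is zero.

At $0$, this holds because $pu'>u'$. At $1$, the $j$th coefficient of $dT/(T-1)^{r+1}$ is $\binom jr$. Now $\binom{pj}{r}$ is $p^r\binom jr$ plus an integral combination of the $\binom{j}{r'}$ with $r'<r$. So the coefficient in question is divisible by $p^{u'}p^{n-2}=0$.
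\end{proof}

\section{The lifting criterion}\label{Scriterion}

Let $\OO=k[[\varpi]]$ and $1\neq\epsilon\in1+\varpi\OO$. Choose a lift $\tilde\epsilon\in1+\varpi W(k)[[\varpi]]$, and set
\begin{equation}\label{Ering}
R=W(k)[[\varpi]]\big/\bigl(\Phi_{p^n}(\tilde\epsilon)\bigr),
\end{equation}
where $\Phi_{p^n}$ is the cyclotomic polynomial. The series $\Phi_{p^n}(\tilde\epsilon)$ has constant term $p$ and is nonzero modulo $p$. So $R$ is a finite extension of $W(k)$ with uniformizer $\varpi$. The image $\zeta$ of $\tilde\epsilon$ is a primitive $p^n$th root of unity, and there is a surjection $\OO\to R/p$ sending $\epsilon$ to $\zeta$.

We recall some Cartier theory (\cite{Zi}). For a $\varpi$-adically complete algebra $A$ over $\OO$ or $R$, let $\hW(A)$ be the set of Witt vectors whose components lie in $\varpi A$ and tend to $0$. It is an ideal of $W(A)$, stable under $F$ and the Verschiebung $V$. A sequence in $\hW(A)$ is \emph{null} if its components tend to $0$ uniformly. With $\mathrm{gh}_i$ the ghost components, the Artin--Hasse exponential
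\[
E(w,X)=\exp\Bigl(\sum_{i\geq0}\mathrm{gh}_i(w)X^{p^i}/p^i\Bigr)
\]
is a homomorphism $\hW(A)\to1+\varpi XA\{X\}$. Here $A\{X\}$ is the ring of power series whose coefficients tend to $0$. Put $\langle w\rangle=E(w,1)$. Then $\langle Vw\rangle=\langle w\rangle$ and $\langle w[a]\rangle=E(w,a)$.

\begin{lemma}\label{Ldwork}
For $x\in\varpi A$, the vector $\tau=(1-V)([1+x]-1)$ lies in $\hW(A)$, and $\langle\tau\rangle=1+x$. Consequently $(1-V^n)([1+x]-1)\in\hW(A)$.
\end{lemma}

\begin{proof}
We work over $\ints_p[[x]]$, where the components $\tau_i$ are divisible by $x$. Put $\Lambda_i=((1+x)^{p^i}-1)/p^i$ and $\Lambda_{-1}=0$. Then $\Lambda_i\to\log(1+x)$ coefficientwise, and
\[
\tau_i+\sum_{r=1}^{i}\tau_{i-r}^{p^r}/p^r=\mathrm{gh}_i(\tau)/p^i=\Lambda_i-\Lambda_{i-1}.
\]
Modulo $x^M$, only the terms with $p^r<M$ survive in the sum, and they depend only on the $\tau_{i-r}$ modulo $x^{M-1}$. By induction on $M$, the $\tau_i$ tend to $0$ coefficientwise. Summing over $i$ gives $\log\langle\tau\rangle=\log(1+x)$.
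\end{proof}

It follows that
\[
\beta:=p^n([\zeta]-1)=-F^n(1-V^n)([\zeta]-1)
\]
lies in $\hW(R)$. For a $p$-torsion-free ring $\mathcal A$ with a Frobenius lift $\phi$, let $\delta\colon\mathcal A\to W(\mathcal A)$ be the ring homomorphism with ghost components $\phi^i$. We give $W(k)\{X\}$ the Frobenius lift with $\phi(X)=X^p$. Lift the $c_j$ of Example~\ref{Elocal} to $W(k)$, keeping almost all of them zero.

\begin{lemma}\label{Lkummer}
Let $g_0=\prod_jE(-\beta\delta(c_j),X^j)$. A $p^n$th root of $g_0$ generates the fraction field of the finite \'etale $R\{X\}$-algebra that lifts the Artin--Schreier--Witt cover of $k[X]$ with class $\sum c_j[X^j]\in W_n(k[X])$.
\end{lemma}

\begin{proof}
Lift the universal pro-finite-\'etale cover of $k[X]$ to $W(k)\{X\}$, and let $\mathcal A$ be the $p$-adic completion of the result. The map $\phi$ extends to $\mathcal A$, with fixed ring $\ints_p$. Let $a=\sum c_jX^j$. Solving successive Artin--Schreier equations, we find $y\in\mathcal A$ with $\phi(y)-y=a$. For $\sigma$ in the fundamental group, $\chi(\sigma):=\sigma(y)-y$ lies in $\ints_p$. Mapping $\delta(y)$ to $W_n(\mathcal A/p)$ shows that $\chi\bmod p^n$ is the character of the given cover.

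Take $\tau$ as in Lemma~\ref{Ldwork} with $1+x=\zeta$, so that $p^n\tau=(1-V)\beta$. For $b\in\mathcal A$, the identity $V(\beta)\delta(b)=V(\beta\,\delta(\phi b))$ gives
\[
\langle\tau\delta(b)\rangle^{p^n}=\langle\beta\,\delta(b-\phi b)\rangle\qquad\text{in }\mathcal A\otimes_{W(k)}R .
\]
Thus $c\mapsto\langle\tau\delta(c)\rangle$ is a homomorphism on $\ints_p$ that kills $p^n\ints_p$ and sends $1$ to $\zeta$. So $\vartheta=\langle\tau\delta(y)\rangle$ satisfies $\sigma(\vartheta)=\zeta^{\chi(\sigma)}\vartheta$. It also satisfies $\vartheta^{p^n}=\langle-\beta\delta(a)\rangle=g_0$.
\end{proof}

\begin{proposition}[Lifting criterion]\label{Pcriterion}
Suppose that the datum of a local $G$-extension as in Example~\ref{Elocal} deforms to an equivariant $\epsilon$-datum over $\OO$. Then the extension lifts over the ring $R$ of (\ref{Ering}). If $m=1$ and $P_1$ has a root in $\OO$, the lift can be chosen with a totally ramified $R$-rational branch point.
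\end{proposition}

\begin{proof}
Let the $a_x$ be as in Lemma~\ref{Lresidues}, represented by integers of absolute value less than $p^n/2$. The product of the $T-[x]$ with $p^i\nmid a_x$ kills $\Gamma$ modulo $p^i$. Its reduction is a power of $T$ that kills $\ol\Gamma$ modulo $p^i$, so its degree is at least $u_i+1$. Hence $P_i$ is separable, and its roots are exactly the $x$ with $p^i\nmid a_x$.

For $a\neq0$ let $f_a=\prod_{a_x=a}(T-x)\in\OO[T]$. Choose a monic $\tilde f_a\in R[T]$ with the same image in $(R/p)[T]$. Since $H$ acts freely on the nonzero classes modulo $p^n$, we can arrange that the roots of $\tilde f_{\alpha a}$ are $\alpha$ times those of $\tilde f_a$. With $X=T^{-1}$, define
\[
g=\prod_a\ \prod_{\tilde f_a(x)=0}(1-x^{p^n}X)^a .
\]
We will show that $g^{1/p^n}$ gives the lift.

\emph{Step 1: $g/g_0$ is a $p^n$th power in $R\{X\}$.} For $p\nmid j$ put
\[
w_j=\sum_aa\sum_{f_a(x)=0}[x]^j,\qquad \tilde w_j=\sum_aa\sum_{\tilde f_a(x)=0}[x]^j .
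\]
These are null sequences in $\hW(\OO)$ and $\hW(R)$. They have the same image in $W(R/p)$, because their components are universal polynomials in the coefficients of the $f_a$ and the $\tilde f_a$. Taking logarithms shows that
\begin{equation}\label{Eg}
g=\prod_{p\nmid j}E(F^n\tilde w_j,X^j)^{-1/j}.
\end{equation}

In $W_n(\OO)$ we have $w_j=\mu\gamma_j$. In particular $\gamma_j\to0$. Also, $\gamma_j$ reduces to $-jF^{-n}c_j$. By Lemma~\ref{Ldwork}, we can therefore write
\[
w_j=\bigl((1-V^n)([\epsilon]-1)\bigr)\,(-jF^{-n}c_j+\gamma_j')+V^nz_j
\]
with null sequences $\gamma_j'$ and $z_j$ in $\hW(\OO)$. Choose null sequences $\tilde\gamma_j'$ and $\tilde z_j$ in $\hW(R)$ with the same images in $W(R/p)$. Then
\[
\tilde w_j=\bigl((1-V^n)([\zeta]-1)\bigr)\,(-j\delta(F^{-n}c_j)+\tilde\gamma_j')+V^n\tilde z_j+t_j,
\]
where $t_j$ is a null sequence with components in $pR$. Applying $F^n$ gives
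\[
F^n\tilde w_j=j\beta\delta(c_j)+p^n\bigl(\tilde z_j-([\zeta]-1)F^n\tilde\gamma_j'\bigr)+F^nt_j .
\]

In (\ref{Eg}), the first term contributes $g_0$. The second contributes a $p^n$th power, since $\hW(R)$ is an ideal. For the third, write $\log\prod_jE(t_j,X^j)^{-1/j}=\sum h_lX^l$, an element of $pXR\{X\}$. Replacing $t_j$ by $F^nt_j$ replaces $h_l$ by $p^nh_{p^nl}$. So the third term contributes the $p^n$th power of $\exp(\sum h_{p^nl}X^l)\in R\{X\}$.

\emph{Step 2: good reduction.} Let $\mathcal B$ be the normalization of $R[[T]]$ in the field obtained by adjoining $g^{1/p^n}$. By Step 1 and Lemma~\ref{Lkummer}, the prime $(\varpi)$ is inert and unramified in $\mathcal B$, with residue extension $k((z))/k((t))$. As $\mathcal B$ is normal of dimension two, it is free over $R[[T]]$. So $\mathcal B/\varpi$ is an order in $k[[z]]$.

We apply the different criterion of \cite{GM1}. Let $d_\eta$ and $d_s$ be the degrees of the discriminants of $\mathcal B[1/p]$ and $k[[z]]$ over their respective bases. Then $d_\eta=d_s+2\dim_k\bigl(k[[z]]/(\mathcal B/\varpi)\bigr)$. Since $\sum a_x\equiv0\pmod{p^n}$, all branch points are among the $x^{p^n}$ with $\tilde f_a(x)=0$. Hence
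\[
d_\eta\leq\sum_x\bigl(p^n-\gcd(a_x,p^n)\bigr)=\sum_{i=1}^n(p^i-p^{i-1})(u_i+1)=d_s .
\]
It follows that $\mathcal B/\varpi=k[[z]]$ and $\mathcal B=R[[Z]]$, and that the points $x^{p^n}$ are distinct.

For $\alpha\in H$, the function $g(\alpha T)$ equals $g(T)^\alpha$ up to $p^n$th powers. So $\mathcal B$ is Galois over $R[[T^m]]$. Its Galois group maps isomorphically onto $G$, because $(\varpi)$ is inert and unramified. For the last assertion, let $x\in\OO$ be a root of $P_1$. Then $p\nmid a_x$, and we choose $\tilde f_{a_x}$ with a root in $R$.
\end{proof}

\section{Existence of deformations}\label{Sexistence}

In the next two propositions, $A$ is a valuation ring of characteristic $p$, of any rank, with maximal ideal $\mathfrak m$ and residue field $\kappa$. We fix $1\neq\epsilon\in1+\mathfrak m$. Both proofs go by induction on $n$, in the notation of Lemma~\ref{Lstep}. The given polar datum is the reduction of $\widetilde\Gamma$ plus $p^{n-1}\ol\omega$, for some $\ol\omega$ with $\Car(\ol\omega)=\ol\eta$. We must lift $\ol\omega$ to a solution of (\ref{Ecartier}).

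\begin{proposition}\label{Porigin}
If $\Frac A$ is algebraically closed, then every equivariant polar datum at $0$ over $\kappa$ deforms to an equivariant $\epsilon$-datum over $A$.
\end{proposition}

\begin{proof}
Put $u=u_n$, $u'=u_{n-1}$ and $d=(u-u')/m$. For $n=1$, take $u'=-1$, $P=1$ and $\eta=0$. Our unknowns are the $d$ coefficients of a monic $f\in A[T^m]$ of degree $u-u'$, and the coefficients $\omega_j$ of $\omega$ with $j\leq u$ and $j\equiv-1\pmod m$. The relation $Pf\omega=0$ expresses the later coefficients as polynomials in these. Both sides of (\ref{Ecartier}) are killed by $Pf$, so that equation amounts to
\[
\omega_{pj}=(\lambda^{1-1/p}\omega_j+\eta_j)^p\qquad(0\leq j\leq u,\ j\equiv-1\bmod m).
\]
Thus there are $d$ more unknowns than equations.

We claim that the special fiber of this system has dimension at most $d$. On it we have $\Car(\omega)=\ol\eta$. Stratify it by the multiplicities in the factorization
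\[
Pf=T^{e_0}\prod_\nu(T^m-y_\nu^m)^{e_\nu},
\]
where the $y_\nu^m$ are distinct and nonzero. A point is determined by the $y_\nu$ and by the polar parts of $\omega$ at $0$ and at the $y_\nu$. The residue at $y_\nu$ is zero, since $\ol\eta$ is regular there. So $y_\nu$ and its polar part account for at most $e_\nu$ parameters.

The polar part at $0$ is $\sum_{j<e_0}b_jT^{-j}dT/T$, with $e_0/m$ coefficients satisfying $b_{pj}=\ol\eta_j^{\,p}$. If $n>1$, Lemma~\ref{Lstep}(ii) forces $pu'<e_0$. So at least $(u'+1)/m$ of these coefficients are prescribed, which is also true for $n=1$. The stratum therefore has dimension at most $(e_0-u'-1)/m+\sum e_\nu=d$, proving the claim.

We can now add $d$ equations over $A$ so that $(T^{u-u'},\ol\omega)$ becomes an isolated point of the special fiber. There are then as many equations as unknowns, so the scheme they define is quasi-finite and flat over $A$ at that point (\cite[11.3.8]{EGA}). As $A$ is henselian, the local ring at that point is finite and flat over $A$. It has a point with values in $\Frac A$, and this point is integral.
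\end{proof}

\begin{proposition}\label{Pcluster}
If $A$ is perfect and henselian, then every polar datum at $1$ over $\kappa$ of type $(p-1,p^2-1,\dots,p^n-1)$ deforms to an $\epsilon$-datum over $A$.
\end{proposition}

\begin{proof}
For $n=1$ the form is $d\ol h$, where $\ol h$ is a polynomial of degree $p-1$ in $(T-1)^{-1}$ without constant term. Lift it to such a polynomial $h$ over $A$, and take
\[
P_1=(T-1)^p(1+\lambda h),\qquad \Gamma=dh/(1+\lambda h).
\]
This is an $\epsilon$-datum because $\lambda\Gamma$ is logarithmic. Note that $P_1(1)=0$.

Let $n>1$. Lift the $a_x\in\ints/p^{n-1}$ of Lemma~\ref{Lresidues}, for $x$ a root of $P$, to $\ints/p^n$ in a Galois invariant way. Adjust the lift at the root $x=1$ so that $\sum a_x=0$. Define a form $B=b\,dT$ over $A$ by
\[
\mu\widetilde\Gamma-\sum_xa_x\frac{dT}{T-[x]}=p^{n-1}B .
\]
Then $PB=0$. Also $B$ reduces to $0$, since all roots of $P$ reduce to $1$. Applying $1-\Car$ gives
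\begin{equation}\label{EB}
B-\Car(B)=\lambda^{1/p}\eta .
\end{equation}
So (\ref{Ecartier}) says exactly that $B+\lambda\omega$ is fixed by $\Car$.

Write $\eta=Q\,dT/P$ and $\ol\omega=\ol U\,dT/\ol P^{\,p}$, and let $\partial=d/dT$. The identity $\Car(a\,dT)=(-\partial^{p-1}a)^{1/p}dT$ shows that $-\partial^{p-1}\ol U=\ol Q^{\,p}$. Together with (\ref{EB}), it also computes the $p$-curvature of $\nabla=\partial-b$:
\[
\nabla^p=-b^p-\partial^{p-1}b=-\lambda\,(Q/P)^p .
\]
Lift $\ol U$ to $U\in A[T]$ and put $g=-\nabla^{p-1}U$. Then $P^{p-1}g$ lies in $A[T]$ and reduces to $\ol P^{\,p-1}\ol Q^{\,p}$. By Lemma~\ref{Lstep}(ii), $\ol Q(1)\neq0$. Hensel's lemma thus gives $P^{p-1}g=ff_1$, where $f$ is monic and reduces to $\ol P^{\,p-1}$, and $f_1$ reduces to $\ol Q^{\,p}$. From $\nabla g=\lambda Q^pU/P^p$ we obtain
\[
\frac{dg}{g}=B+\lambda\,\frac{Q^pU\,dT}{Pff_1}.
\]

The polynomial $f_1$ is invertible in $A[T]/(Pf)$. Let $U_1$ be the remainder of $Q^pU/f_1$ modulo $Pf$, and put $\omega=U_1\,dT/(Pf)$. Then $\omega$ reduces to $\ol\omega$. Taking polar parts at the roots of $Pf$ gives $B+\lambda\omega=d\log(f/P^{p-1})$, which is fixed by $\Car$.
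\end{proof}

We need these results for data with bounded denominators. Let $K$ be a valued field and $\pi$ a nonzero element of its maximal ideal. A polar datum $\Gamma$ at $y\in\{0,1\}$ over $K$ is \emph{$C$-bounded} if $[\pi]^C\Gamma$ has integral coefficients and the $\ell_i^{-1}$ are integral. An $\epsilon$-datum $(P_1,\dots,P_n;\Gamma')$ of the same type is \emph{close} to $\Gamma$ if
\[
\pi^{-1}\bigl(P_i-(T-y)^{u_i+1}\bigr)\qquad\text{and}\qquad[\pi]^{-1}(\Gamma'-\Gamma)
\]
have integral coefficients. The second condition need only be tested on the first $2(u_n+1)$ coefficients, because $\Gamma'-\Gamma$ is killed by the monic integral polynomial $[P_n](T-y)^{u_n+1}$.

\begin{corollary}\label{Cbounded}
Fix $C$ and a type. The following holds for every sufficiently large power $N$ of $p$. Let $K$ be a henselian valued field of characteristic $p$, let $\pi$ be as above, and let $\epsilon\neq1$ satisfy $\epsilon\equiv1\pmod{\pi^N}$. Let $\Gamma$ be a $C$-bounded polar datum of the given type over $K$.
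\begin{enumerate}[\upshape(i)]
\item If $\Gamma$ is an equivariant datum at $0$ and $K$ is algebraically closed, then some equivariant $\epsilon$-datum over $K$ is close to $\Gamma$.
\item If $\Gamma$ is a datum at $1$ of type $(p-1,\dots,p^n-1)$, then some $\epsilon$-datum over $K^{1/N}$ is close to $\Gamma$.
\end{enumerate}
\end{corollary}

\begin{proof}
The assertion for one $N$ implies it for all larger ones. If it fails, choose a counterexample for each $N$ and form a non-principal ultraproduct $(K,\OO_K,\pi,\epsilon,\Gamma)$. The ring $\OO_K[1/\pi]$ is a henselian valuation ring, and its maximal ideal $\bigcap_r\pi^r\OO_K$ contains $\epsilon-1$. Let $A$ be its perfection.

The datum $\Gamma$ is defined over $A$ and its leading coefficients are units, so it reduces to a polar datum. Proposition~\ref{Porigin} or~\ref{Pcluster} gives an $\epsilon$-datum over $A$ with the same reduction. This datum is close to $\Gamma$. Its finitely many coordinates lie in $K^{1/N_0}$ for some $N_0$. The existence of such a datum is a first-order condition. By {\L}o\'s's theorem it holds for one of the counterexamples with $N\geq N_0$, a contradiction.
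\end{proof}

\section{Splitting the pole}\label{Suniform}

Let $\ol\Gamma=\sum\ol\gamma_jT^{-j}dT/T$ be as in Example~\ref{Elocal}, and put $u_0=v_0=0$. For $1\leq l\leq n$, let $d_l$ be the largest positive integer with
\[
d_l\equiv1+mpl\pmod{mpn},\qquad mpd_l\leq u_l-pu_{l-1},
\]
or $0$ if there is none. The nonzero $d_l$ are distinct and congruent to $1$ modulo $mp$. Define $v_l$ by
\[
v_l-pv_{l-1}=u_l-pu_{l-1}-mpd_l .
\]
Then $0\leq v_l-pv_{l-1}<m^2p^2n$ and $v_l\equiv u_l\pmod{mp}$. In particular $v_1\geq1$, and $(v_1,\dots,v_n)$ lies in a finite set depending only on $p$, $m$ and $n$.

Let $K$ be an algebraic extension of $k((\pi))$. The polynomial
\[
D_i=\prod_{l\leq i,\ d_l>0}\Bigl(T^{md_lp^{i-l+1}}-[\pi]^{mp^{i-l+1}}\Bigr)
\]
has degree $u_i-v_i$. Consider the pairs $(i,j)$ with $v_i-u_i<j\leq v_i$, $p\nmid j$ and $j\equiv-1\pmod m$. For $b_{ij}\in\OO_K$, set
\[
\Theta=\sum_{i,j}p^{i-1}[b_{ij}]\,\frac{T^{-j}}{D_i}\,\frac{dT}{T},\qquad \Gamma(b)=\sum_{r=0}^{n-1}\phi^r\Theta .
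\]
Here $\phi$ acts by $F$ on coefficients and by $T\mapsto T^p$, so that $\phi(dT/T)=p\,dT/T$. Since $\Car(\Theta)=0$ and $\Car\phi=p$, we have $\Car(\Gamma(b))=p\Gamma(b)$.

For $p\nmid J$ we can write $\ol\gamma_J=\sum_ip^{i-1}[\ol b_{i,J-u_i+v_i}]$, the sum running over the $i$ with $u_i\geq J$. This defines elements $\ol b_{ij}\in k$. \emph{We assume from now on that $b_{ij}$ reduces to $\ol b_{ij}$.} Then $\Gamma(b)$ reduces to $\ol\Gamma$.

If $d_l>0$, let $Y_l=\{y\in\ol K: y^{md_l}=\pi^m\}$. Otherwise let $Y_l$ be empty.

\begin{lemma}\label{Lsplit}
There is a constant $C$, depending only on $p$, $m$ and $n$, and a decomposition
\[
\Gamma(b)=\Gamma_0(T)+\sum_{l=1}^n\ \sum_{y\in Y_l}p^{l-1}\,\Gamma_y(T/[y])
\]
with the following properties.
\begin{enumerate}[\upshape(i)]
\item The form $\Gamma_0$ is a $C$-bounded equivariant polar datum at $0$ over $K$ of type $(v_1,\dots,v_n)$. The Witt components of its coefficients are polynomials over $\Fp[\pi^{\pm1}]$ in the $b_{ij}$ with $j>0$. These polynomials depend only on the $v_l$ and the numbers $\min(d_l,v_n+1)$.
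\item For $y\in Y_l$, the form $\Gamma_y$ is a $C$-bounded polar datum at $1$ over $K(y)$ of type $(p-1,\dots,p^{n-l+1}-1)$. For $\alpha\in H$ and $\sigma\in\Gal(K^{\mathrm{sep}}/K)$, we have $\Gamma_{\alpha\sigma(y)}=\alpha\sigma(\Gamma_y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be an upper bound for $(v_n+1)nmp^n$. Since $\phi^r(D_i)$ divides $D_{i+r}$ and $p^rv_i\leq v_{i+r}$, collecting terms gives
\[
\Gamma(b)=\sum_{i=1}^np^{i-1}\frac{U_i\,dT}{T^{v_i+1}D_i},\qquad U_i\in W_n(\OO_K)[T^m],\quad\deg U_i\leq u_i .
\]
The image of $U_i(0)$ in $k$ is the $i$th leading coefficient of $\ol\Gamma$, so $U_i(0)$ is a unit.

The polynomial $D_i$ is the product of the pairwise comaximal factors $T^q-[y]^q$, for $l\leq i$, $y\in Y_l$ and $q=p^{i-l+1}$. Our decomposition is the resulting partial fraction expansion. The part at $y$ is killed by a power of $T-[y]$, also for $y=0$. A decomposition with this property is unique, and $\Car$ preserves the property. So each part satisfies $\Car=p$, and the parts have the stated symmetries.

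The leading coefficients of $\Gamma_0$ are the $U_i(0)/D_i(0)$ modulo $p$. Expanding $1/D_i$ modulo $T^{v_i+1}$ introduces a denominator dividing $[\pi]^C$. The terms with $j<0$ are regular at $0$, and the factors of $D_i$ with $d_l>v_n$ are constant modulo $T^{v_n+1}$. This proves (i).

For (ii), put $S=T/[y]$. Then
\[
\Gamma_y=\sum_{e=1}^{n-l+1}p^{e-1}\frac{M_e\,dS}{S^{p^e}-1}.
\]
With $i=l+e-1$ and $q=p^e$, the numerator $M_e$ is the class modulo $S^q-1$ of $U_i([y]S)$ divided by
\begin{equation}\label{Ecofactor}
[y]^{v_i}S^{v_i+1}D_i([y]S)/(S^q-1).
\end{equation}
We examine these in the local ring $W_n(\OO_{K(y)})[S]/(S^q-1)$. There $U_i([y]S)$ is a unit, as $|y|<1$. The $l$th factor of $D_i$, divided by $S^q-1$, equals $md_l[\pi]^{mq}$, and $md_l$ is a unit. Every other factor has the form $[y^a]S^a-[\pi^c]$ with $c\leq mp^n$. Here $|y^a|\neq|\pi^c|$, because the nonzero $d_{l'}$ are distinct. Such a factor is a unit times the Teichm\"uller lift of the larger of $y^a$ and $\pi^c$.

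So (\ref{Ecofactor}) is a unit times $[z_e]$, for some $z_e$ with $|\pi|^C\leq|z_e|\leq1$. Hence $M_e$ is a unit times $[z_e]^{-1}$.

Finally, $S^{p^{e'}}-1\equiv(S-1)^{p^{e'}}\pmod p$. By the geometric series, the summand of index $e'<e$ has, modulo $p^e$, a pole at $1$ of order at most $(e-e'+1)p^{e'}<p^e$. Therefore $\Gamma_y$ has the stated type, and its leading coefficients are the $M_e(1)$ modulo $p$.
\end{proof}

The next lemma handles the parameters that remain in $\Gamma_0$.

\begin{lemma}\label{Lalteration}
Let $\mathcal Y$ be an affine scheme of finite type over $\Fb[[\pi]]$. There is a finite extension $\Fb[[\varpi]]$ of $\Fb[[\pi]]$ such that, for every $k$, each point of $\mathcal Y$ over the valuation ring of $\ol{k((\pi))}$ has the same reduction as some point of $\mathcal Y(k[[\varpi]])$.
\end{lemma}

\begin{proof}
Such a point factors through a reduced irreducible component that dominates the base. So we may assume that $\mathcal Y$ is integral and flat, of dimension $d$. By \cite[Theorem 6.5]{dJ}, there is a proper surjection $\mathcal Y_1\to\mathcal Y$ with $\mathcal Y_1$ of dimension $d$ and strictly semistable over a finite extension $\Fb[[\varpi_1]]$.

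Every $k$-point of the special fiber of $\mathcal Y$ comes from one of $\mathcal Y_1$. After base change to $k[[\varpi_1]]$, the complete local ring there is
\[
k[[\varpi_1,x_1,\dots,x_d]]/(x_1\cdots x_r-\varpi_1),\qquad 1\leq r\leq d .
\]
This ring has a point over $k[[\varpi]]$, where $\varpi^d=\varpi_1$.
\end{proof}

\begin{proposition}\label{Puniform}
There is an element $1\neq\epsilon\in1+\varpi\Fb[[\varpi]]$, depending only on $p$, $m$ and $n$, with the following property. Every datum $\ol\Gamma$ as in Example~\ref{Elocal}, over every $k$, deforms to an equivariant $\epsilon$-datum over $k[[\varpi]]$ such that $P_1$ has a root in $k[[\varpi]]$.
\end{proposition}

\begin{proof}
Take $C$ from Lemma~\ref{Lsplit}. Choose $N$ so that Corollary~\ref{Cbounded} holds for $C$ and for the finitely many types occurring in that lemma. Put $\epsilon=1+\pi^N$.

We begin with the pole at the origin. Consider the triples consisting of elements $(b_{ij})_{j>0}$, an equivariant $\epsilon$-datum $(P_{0,1},\dots,P_{0,n};\Gamma_0')$ close to $\Gamma_0$, and a root of $P_{0,1}$. As coordinates for such a triple, take
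\begin{itemize}
\item the $b_{ij}$ and the root,
\item the coefficients of the polynomials $\pi^{-1}(P_{0,i}-T^{v_i+1})$,
\item the Witt components of the first $2(v_n+1)$ coefficients of $[\pi]^{-1}(\Gamma_0'-\Gamma_0)$.
\end{itemize}
After clearing denominators and $p$th roots, the triples are the integral points of an affine scheme $\mathcal Y$ of finite type over $\Fb[[\pi]]$. By Lemma~\ref{Lsplit}(i), only finitely many schemes $\mathcal Y$ occur as $\ol\Gamma$ and $k$ vary. Choose one extension $\Fb[[\varpi]]$ that satisfies Lemma~\ref{Lalteration} for all of them.

Now fix $\ol\Gamma$, and let $K=k((\varpi))$. Corollary~\ref{Cbounded}(i) gives an integral point of $\mathcal Y$ over $\ol K$ with $b_{ij}=\ol b_{ij}$. By Lemma~\ref{Lalteration}, there is a point over $\OO_K$ with the same reduction. This point provides new lifts $b_{ij}\in\OO_K$ for $j>0$, together with a datum $(P_{0,\bullet};\Gamma_0')$ over $K$ and a root of $P_{0,1}$ in $\OO_K$. We use these lifts, and keep $b_{ij}=\ol b_{ij}$ for $j<0$.

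We turn to the other poles. The group $H\times\Gal(K^{\mathrm{sep}}/K)$ acts on $Y_l$. If $\alpha\sigma(y)=y$, then $\alpha^{d_l}=1$, because $y^{d_l}\in H\pi\subset K$. As $d_l\equiv1\pmod m$, this forces $\alpha=1$. For one $y$ in each orbit, Corollary~\ref{Cbounded}(ii) gives an $\epsilon$-datum $(P_{y,\bullet};\Gamma_y')$ over $K(y)^{1/N}$ close to $\Gamma_y$. We extend it to the orbit by
\[
P_{\alpha\sigma(y),\bullet}=\sigma(P_{y,\bullet}),\qquad\Gamma'_{\alpha\sigma(y)}=\alpha\sigma(\Gamma'_y),
\]
which is well defined by our description of the stabilizer. Set
\begin{align*}
\Gamma&=\Gamma_0'+\sum_l\sum_{y\in Y_l}p^{l-1}\,\Gamma_y'(T/[y]),\\
P_i&=P_{0,i}\prod_{l\leq i}\ \prod_{y\in Y_l}y^{p^{i-l+1}}P_{y,i-l+1}(T/y).
\end{align*}

The substitution $T\mapsto T/[y]$ commutes with $\Car$, and $\deg P_i=v_i+1+\deg D_i=u_i+1$. So this is an $\epsilon$-datum of type $(u_1,\dots,u_n)$. It is equivariant and Galois invariant by construction, and hence is defined over $K^{1/N}$. All roots of $P_i$ have positive valuation. The form $\Gamma-\Gamma(b)$ is $[\pi]$ times an integral form. So the datum is integral and reduces to $\ol\Gamma$. We finish by renaming $\varpi^{1/N}$ as $\varpi$.
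\end{proof}

\begin{proof}[Proof of Theorems~\ref{Tmain} and~\ref{Tdihedral}]
Tame extensions lift over $W(k)$, so let $n\geq1$. Suppose first that $G$ is non-abelian or $m=1$. We may assume that $m\mid p-1$, as otherwise there is nothing to prove. Take $\epsilon$ from Proposition~\ref{Puniform}, lift it to $\tilde\epsilon\in1+\varpi W(\Fb)[[\varpi]]$, and let
\[
R_G=W(\Fb)[[\varpi]]/(\Phi_{p^n}(\tilde\epsilon)).
\]
Then $R_G\otimes_{W(\Fb)}W(k)$ is the ring (\ref{Ering}), and Proposition~\ref{Pcriterion} gives the lift.

It remains to treat $G=\ints/p^n\times\ints/m$, with any $m$ prime to $p$. Such an extension is the compositum of a $\ints/p^n$-extension of $k[[t]]$ with $k[[t^{1/m}]]$. Lift the first to $R[[Z]]/R[[T]]$ with a totally ramified branch point $x\in R$. Then $T-x$ is a unit times $(Z-z_0)^{p^n}$, for some $z_0\in R$. Adjoining $(T-x)^{1/m}$ and normalizing thus gives $R[[(Z-z_0)^{1/m}]]$, which is a lift. So we may take $R_G=R_{\ints/p^n}$.
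\end{proof}

\section{The size of the ring}\label{Ssize}

\subsection{A lower bound}
We prove Theorem~\ref{Tsharp}(i). It is a consequence of the following theorem of Green and Matignon (\cite[III, Theorem 3.1]{GM2}): if an automorphism of order $p$ of $R[[Z]]$ has nontrivial reduction and $u+1$ geometric fixed points, with $0<u<p$, then any two of these points are at distance $|\zeta_p-1|^{1/u}$.

Passing to the quotient $\ints/p\rtimes\ints/m$, we may assume that $n=1$. Write $u=u_1$. Since a lift exists, $m\mid u+1$. By averaging, choose $Z$ so that $\ints/m$ acts by $Z\mapsto\alpha Z$, for $\alpha\in H$. If $\sigma$ has order $p$, then $\sigma(Z)-Z$ is a unit times a distinguished polynomial $P\in R[Z]$ of degree $u+1$. The roots of $P$ are the fixed points of $\sigma$.

These roots are distinct and are permuted by $H$. Since $m>1$ divides their number, none of them is $0$. Each root $x$ therefore satisfies $|x|=|x-\alpha x|=|\zeta_p-1|^{1/u}$, where $1\neq\alpha\in H$. Considering $P(0)\in R$, we get
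\[
u(p-1)\mid(u+1)\,e(R).
\]
In particular $u\mid e(R)$.

For $D_{p^n}$, every odd $u<p$ occurs as a first jump. The case $u=1$ gives $e(R)=e'(p-1)/2$ for an integer $e'$. The other cases then give $u\mid e'$. So $L\mid e'$, as required. \qed

\subsection{\texorpdfstring{$D_p$}{Dp}}\label{SDp}
We prove Theorem~\ref{Tsharp}(ii). Since $p\nmid e_p$, the ring $W(k)$ has a unique extension of degree $e_p$, and it is contained in every $R$ with $e_p\mid e(R)$. It suffices to lift over this extension. For $p\geq17$ we have
\[
L\geq(p-2)(p-4)(p-6)(p-8)(p-10)/3>3p^3 .
\]

A $D_p$-extension with jump $u$ has an equation $y^p-y=ct^{-u}$ in a suitable odd parameter $t$, where $c\in k^\times$ can be prescribed. Here $u$ is odd and prime to $p$. Write $u=w+2r+2pd$ with $d\geq0$ and $0<w<p$ odd, where either $r=0$, or $w=p-2$ and $2\leq r\leq(p+1)/2$.

Let $\OO=k[[\varpi]]$ and $\pi=\varpi^w$. Let $A$ be $1$ if $d=0$, let it be $T^d-\pi$ if $d$ is odd, and let it be $(T^{d-1}-\pi)(T-\pi)$ otherwise. Then $D=(T-\pi)^rA^p$ is a product of $M<3p$ binomials $T^a-\pi$ with $a$ odd, at most two of which are distinct. The form
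\[
\omega=\frac{dT}{T^{w+1}D(T)D(-T)}
\]
reduces to $\pm dT/T^{u+1}$. It is exact, being a $p$th power times $T^{-w-1}dT$ or $T(\pi^2-T^2)^{-r}dT$. Its partial fraction expansion is $\omega=\omega_0+\omega_+(T)-\omega_+(-T)$, where $\omega_0$ is the polar part at $0$ and $\omega_+=b\,dT/D$. We approximate $\varpi^L\omega_+$ and $\varpi^L\omega_0$ by logarithmic forms. All congruences below refer to expansions in $T^{-1}$.

\emph{The form $\omega_+$.} Each of the ideals $(T^a-\pi,T^{a'}+\pi)$ and $(T^a-\pi,T)$ of $\OO[T]$ contains $\pi$. If $\pi\in(f,g)$, then $\pi^{i+j}\in(f^i,g^j)$. Multiplying over pairs of distinct factors, we see that $(D(T),T^{w+1}D(-T))$ contains $\pi^{3M+2(M+w+1)}$. Hence $\pi^{17p}b\in\OO[T]$.

The form $b\,dT/(T-\pi)^r$ is exact, so we can integrate it term by term in powers of $T-\pi$. This gives $\omega_+=dh$, where $h$ vanishes at infinity, has denominator $(T-\pi)^{\max(r-1,0)}A^p$, and has numerator in $\pi^{-17p}\OO[T]$. The form $\rho_+=d\log(1+\varpi^Lh)$ has at most $\deg D$ poles, all of positive valuation. Since $L>34p^2$, we have $\varpi^{-L}\rho_+\equiv\omega_+\pmod\varpi$.

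\emph{The form $\omega_0$.} Write $\omega_0=\sum b_jT^{-j}dT/T$, over odd $j\leq w$. Then $b_w=\pi^{-2M}$ and $b_j\in\pi^{-2M-(w-j)}\OO$. Let $\theta=\varpi^{L/w-2M}$, so that $\theta^w=\varpi^Lb_w$ and $\theta/\pi\in\varpi\OO$. The elements $\varpi^Lb_j/\theta^j$ are then integral, and they reduce to $1$ for $j=w$ and to $0$ for $j<w$. Consider the equations
\[
2\sum_{i=1}^{(w+1)/2}a_ix_i^{\,j}=\varpi^Lb_j/\theta^j\qquad(j=1,3,\dots,w).
\]
The squares $i^2$ are distinct and nonzero in $\Fp$. By Vandermonde's determinant, the reduced equations have a solution with $x_i=i$ and $a_i\in\Fp^\times$, and the Jacobian in the $x_i$ is invertible there. Hensel's lemma gives a unique solution with these $a_i$ and with $x_i\in i+\varpi\OO$. Put
\[
\rho_0=\sum_ia_i\,d\log\frac{T-\theta x_i}{T+\theta x_i}.
\]
This form agrees with $\varpi^L\omega_0$ modulo $\theta^{w+2}$. Since $L>Mw(w+2)$, the element $\theta^{w+2}$ is divisible by $\varpi^{L+1}$.

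\emph{The lift.} The logarithmic form $\rho=\rho_0+\rho_+(T)-\rho_+(-T)$ has an even denominator of degree $w+1+2\deg D=u+1$, and $\varpi^{-L}\rho\equiv\omega\pmod\varpi$. Take both $\epsilon$ and $\tilde\epsilon$ to be $(1+\varpi^L)/(1-\varpi^L)$. Then $\rho/(\epsilon-1)$ is an equivariant $\epsilon$-datum that deforms $\pm\frac12T^{-u}dT/T$. Proposition~\ref{Pcriterion} gives a lift $R'[[Z]]$ over a ring $R'$ with $e(R')=L(p-1)$.

It remains to descend to the fixed ring $R_0$ of the involution $\iota\colon\varpi\mapsto-\varpi$ of $R'$, which has $e(R_0)=e_p$. Note that $\iota(\zeta)=\zeta^{-1}$. The elements $\pi$, $\theta$ and $\varpi^L$ are odd powers of $\varpi$. So $\varpi^L\omega$, $\varpi^Lh$ and the $x_i$, and therefore $\rho$, are invariant under $(\varpi,T)\mapsto(-\varpi,-T)$.

In the proof of Proposition~\ref{Pcriterion}, lift each $f_a$ by taking Teichm\"uller lifts of its coefficients as a series in $\varpi$ and $T$. The Kummer function then satisfies $\iota(g)(T)=g(-T)=g(T)^{-1}$. So $\iota$ extends to an involution of $R'[[Z]]$ that fixes $T$ and inverts $g^{1/p}$. It commutes with the generators $g^{1/p}\mapsto\zeta g^{1/p}$ and $(T,g^{1/p})\mapsto(-T,g^{-1/p})$ of $D_p$. Its reduction lies in $\Gal(k((z))/k((t)))\cong\ints/p$, and so is trivial. After replacing $Z$ by $(Z+\iota Z)/2$, the fixed ring of $\iota$ is $R_0[[Z]]$. This is the required lift. \qed

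\begin{thebibliography}{DDKOT}

\bibitem[BW]{BW} I.~Bouw and S.~Wewers, \emph{The local lifting problem for dihedral groups}, Duke Math. J. 134 (2006).

\bibitem[CGH1]{CGH1} T.~Chinburg, R.~Guralnick and D.~Harbater, \emph{Oort groups and lifting problems}, Compos. Math. 144 (2008).

\bibitem[CGH2]{CGH2} T.~Chinburg, R.~Guralnick and D.~Harbater, \emph{The local lifting problem for actions of finite groups on curves}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[DDKOT]{DDKOT} H.~Dang, S.~Das, K.~Karagiannis, A.~Obus and V.~Thatte, \emph{Local Oort groups and the isolated differential data criterion}, arXiv:1912.12797.

\bibitem[DV]{DV} H.~Dang and A.~Vasiu, \emph{On lifting representations and actions on curves of the metacyclic groups $C_{p^s}\rtimes C_m$}, arXiv:2609.03191.

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

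\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, troisi\`eme partie, Publ. Math. IH\'ES 28 (1966).

\bibitem[GM1]{GM1} B.~Green and M.~Matignon, \emph{Liftings of Galois covers of smooth curves}, Compos. Math. 113 (1998).

\bibitem[GM2]{GM2} B.~Green and M.~Matignon, \emph{Order $p$ automorphisms of the open disc of a $p$-adic field}, J. Amer. Math. Soc. 12 (1999).

\bibitem[Ha]{Ha} T.~Hayashi, \emph{The strong Oort conjecture in odd characteristic}, arXiv:2612.26207.

\bibitem[KR]{KR} J.~Kalita and A.~Ray, \emph{The refined local lifting conjecture for metacyclic groups}, arXiv:2611.29297. First version: \emph{The local lifting conjecture for dihedral groups of order $2p^n$}.

\bibitem[KT]{KT} A.~Kontogeorgis and A.~Terezakis, \emph{A new obstruction to the local lifting problem}, arXiv:2304.08377.

\bibitem[KW]{KW} M.~Kosters and D.~Wan, \emph{Genus growth in $\ints_p$-towers of function fields}, Proc. Amer. Math. Soc. 146 (2018).

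\bibitem[Ma]{Ma} S.~Matsuda, \emph{Local indices of $p$-adic differential operators corresponding to Artin--Schreier--Witt coverings}, Duke Math. J. 77 (1995).

\bibitem[Ob1]{Ob1} A.~Obus, \emph{A generalization of the Oort conjecture}, Comment. Math. Helv. 92 (2017).

\bibitem[Ob2]{Ob2} A.~Obus, \emph{Lifting of curves with automorphisms}, arXiv:1703.01191.

\bibitem[OW]{OW} A.~Obus and S.~Wewers, \emph{Cyclic extensions and the local lifting problem}, Ann. of Math. 180 (2014).

\bibitem[Po]{Pop} F.~Pop, \emph{The Oort conjecture on lifting covers of curves}, Ann. of Math. 180 (2014).

\bibitem[Pu]{Pu} A.~Pulita, \emph{Rank one solvable $p$-adic differential equations and finite abelian characters via Lubin--Tate groups}, Math. Ann. 337 (2007).

\bibitem[SOS]{SOS} T.~Sekiguchi, F.~Oort and N.~Suwa, \emph{On the deformation of Artin--Schreier to Kummer}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).

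\bibitem[Zi]{Zi} T.~Zink, \emph{Cartiertheorie kommutativer formaler Gruppen}, Teubner, Leipzig, 1984.

\end{thebibliography}

\end{document}
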